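\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\fB}{\mathfrak B}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inn}{\mathrm{in}}

\title{GLOBAL SOLUTIONS OF THE KP-II EQUATION FOR BOUNDED INITIAL DATA WITHOUT DECAY OR PERIODICITY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\textbf{Abstract}

The known global results for the KP-II equation require the initial datum to be periodic, to be a localized perturbation of a special solution, or to decay in one direction. We prove global existence, uniqueness and continuous dependence for all real data $\partial_x^2\Phi$ such that $\nabla\Phi$ and its derivatives are bounded on the plane. No decay, recurrence or smallness is assumed.

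\textbf{Keywords}: KP-II equation; non-decaying data; $\tau$-functions; Airy line ensemble; dressing operators; regularized determinants.

\section{Introduction}

We write the Kadomtsev--Petviashvili II equation as the system
\begin{equation}\label{KP}
12\,\partial_tu=\partial_x^3u+6u\,\partial_xu+3\,\partial_yv,\qquad \partial_xv=\partial_yu,\qquad u|_{t=0}=u_0,\qquad (x,y)\in\R^2 .
\end{equation}
The function $\tilde u(t)=u(-12t)$ then solves the more familiar equation
\[
\partial_x(\tilde u_t+\tilde u_{xxx}+6\tilde u\tilde u_x)+3\tilde u_{yy}=0 .
\]
Bourgain \cite{Bo} proved global well-posedness in $L^2(\R^2)$ and $L^2(\mathbb T^2)$. Molinet, Saut and Tzvetkov \cite{MST} treated the cylinder $\R\times\mathbb T$ and square integrable perturbations of a non-localized travelling wave, such as the line soliton; see also Mizumachi \cite{Mi}. The inverse scattering method has been developed for localized data \cite{Wi,Ch} and for localized perturbations of multi-solitons \cite{BPP}. Very recently Quastel and Rodriguez \cite{QRo} expressed the solution as an expectation over the Airy line ensemble. They solved \eqref{KP} for $t>0$ when $u_0$ is bounded and decays exponentially as $x\to-\infty$, the side from which the radiation arrives. They also extended their formula to $u_0\in L^2(\R^2)$.

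For the KdV equation, all smooth bounded data are now known to give global solutions. This was shown by Zhang \cite{Zh}, using Kotani's construction of the flow \cite{Ko}, and by a different method by Wang \cite{Wa}. Our aim is to solve the corresponding problem for KP-II, where we know of no global result for general data that decay in no direction. The proofs for KdV use a self-adjoint Lax operator or coercive conservation laws of high order. The Lax operator of KP-II is the heat operator $\partial_y-\partial_x^2-u$, and even its Hamiltonian is indefinite.

Let $C_b^\infty$ be the space of smooth functions on $\R^2$ whose derivatives of all orders $k\ge0$ are bounded, with the supremum norms $\|\cdot\|_{C^k}$. A \emph{solution} on an interval $J\ni0$ is a pair of real functions
\[
u\in C^1(J;C_b^\infty),\qquad v\in C(J;C_b^\infty)
\]
satisfying \eqref{KP}. Some constraint on the low frequencies of $u_0$ is unavoidable: for $u_0=\cos y$ the equation $v_x=u_y$ has no bounded solution. We use a bounded version of the usual mass constraint \cite{MST2}. Set
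\[
\cL=\{\Phi:\R^2\to\R\ ;\ \partial_x\Phi,\ \partial_y\Phi\in C_b^\infty\}/\text{constants}.
\]
A \emph{box} is a set $\{\Phi\in\cL;\ \|\nabla\Phi\|_{C^k}\le M_k\text{ for all }k\}$ with given numbers $M_k$. We say that $b_n\to b$ \emph{locally} if $(b_n)$ is bounded in $C_b^\infty$ and converges pointwise, and that $\Phi_n\to\Phi$ locally if $\nabla\Phi_n\to\nabla\Phi$ locally. Boxes are convex, invariant under translations, and compact for local convergence. The main result is

\begin{theorem}\label{T1}
For every $\Phi\in\cL$ the equation \eqref{KP} has a solution on $J=\R$ with $u(0)=\Phi_{xx}$ and $v(0)=\Phi_{xy}$. For every box $\fB$, $T>0$ and $k\ge0$ there is a constant $C$ such that
\begin{equation}\label{main}
\|u(t)-\Phi_{xx}\|_{C^k}+\|v(t)-\Phi_{xy}\|_{C^k}\le C|t|^{1/3}\qquad(\Phi\in\fB,\ |t|\le T).
\end{equation}
\end{theorem}

Uniqueness needs no condition at infinity besides boundedness.

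\begin{theorem}\label{T2}
Let $(u,v)$ and $(u',v')$ be solutions on an interval $J\ni0$ with $u(0)=u'(0)$. Then $u=u'$, and $v-v'$ is a function of $t$ alone.
\end{theorem}

The dependence on the data is described by

\begin{theorem}\label{T3}
Let $\fB$ be a box and $T>0$. The solutions of Theorem \ref{T1} have the following properties.\newline
(i) For $\Phi,\Phi'\in\fB$, $|t|\le T$ and $k\ge0$,
\[
\|u(t)-u'(t)\|_{C^k}+\|v(t)-v'(t)\|_{C^k}\le C(\fB,T,k)\,\|\nabla\Phi-\nabla\Phi'\|_{C^{k+8}} .
\]
(ii) If $\Phi_n\to\Phi$ locally, then $(u_n,v_n)\to(u,v)$ with all spatial derivatives, uniformly on compact subsets of $\R\times\R^2$.
\end{theorem}

A constant $c$ may be added to the datum, since $c+u(t,x+ct/2,y)$ is again a solution. The theorems therefore apply to the following data, and to their sums.

\begin{example}\normalfont
1. Every real $u_0\in C_b^\infty$ whose Fourier transform vanishes on a strip $|\xi|<\delta$, where $\xi$ is dual to $x$. Here $\Phi=\partial_x^{-2}u_0\in C_b^\infty$. Another choice is $\Phi(z)=\sum_{n\in\mathbb Z^2}c_n\phi(z-n)$ with real $\phi\in C_c^\infty$ and an arbitrary bounded real sequence $(c_n)$.\newline
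2. Webs of line solitons: $\Phi=2\log\sum_{j=1}^nc_je^{p_jx+q_jy}$ with $c_j>0$ and arbitrary real $p_j,q_j$.\newline
3. Quasi-periodic data $u_0=F(x\alpha+y\beta)$ of any size, where $F\in C^\infty(\mathbb T^d)$ is real, $\beta\in\R^d$ is arbitrary, and $|n\cdot\alpha|\ge c|n|^{-\gamma}$ for $n\in\mathbb Z^d\setminus\{0\}$. By Theorem \ref{T3}(i) the solution stays quasi-periodic with the same frequencies.
\end{example}

We do not treat data for which every choice of $\nabla\Phi$ is unbounded, and we do not estimate the growth of the constants in $T$. Nor do we claim that the class of data is invariant. The solution is constructed at each time directly from $u_0$.

The proof starts from the $\tau$-function of \cite{QRo} for compactly supported data. The integrals defining it diverge for our data, so we need bounds that do not depend on the support. A unitary transformation of the Stark operator \cite{AH} turns the heat operator into the $\bar\partial$ operator in a spectral variable $\kappa$. Two terms of Sato's dressing series \cite{SW} then replace the non-decaying potential by an operator of order $|\kappa|^{-2}$, and the distant part of the datum becomes a small perturbation. The remaining part is large. For it we use the scheme of Kotani \cite{Ko}, in which the positivity of a regularized $\tau$-function yields the invertibility of an operator. Here the $\tau$-function is log-convex in the datum, which makes the invertibility uniform.

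Section 2 sets up the weighted spaces, and Section 3 collects the facts on $\tau$-functions. Section 4 proves the uniform invertibility. Section 5 isolates the divergent term. Theorems \ref{T1} and \ref{T3} are proved in Section 6. Section 7, which is independent of Sections 2--6, proves Theorem \ref{T2}.

\section{Weighted spaces and the Cauchy operator}

We transfer the heat operator to the $\kappa$-plane and describe how bounded functions of $(x,y)$ act there. Throughout, $\chi\in C_c^\infty((-2,2))$ is even, $0\le\chi\le1$, and $\chi=1$ on $[-1,1]$. We write $\jb{\kappa}=(1+|\kappa|^2)^{1/2}$.

Put $s=x+y^2$ and $\tilde b(s,y)=b(s-y^2,y)$. The substitution $\psi=e^{xy+2y^3/3}f(s,y)$ turns $\partial_y-\partial_x^2$ into $\partial_y-\partial_s^2+s$. Define
\[
(Uf)(\kappa)=e^{-ip^3/3}\int_\R e^{-ips}f(s,y)\,ds,\qquad\kappa=y+ip\in\C .
\]
The map $U/\sqrt{2\pi}$ is unitary on $L^2$, and $U$ is a bijection of $\mathcal S$ and of $\mathcal S'$. Direct computation gives
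\begin{equation}\label{U}
U(y+\partial_s)U^{-1}=\kappa,\qquad U(\partial_y-\partial_s^2+s)U^{-1}=P:=\partial_y+i\partial_p=2\bar\partial ,
\end{equation}
and
\begin{equation}\label{UAi}
U\Ai=1,\qquad\int Uf=2\pi\iint\Ai(s)f(s,y)\,ds\,dy .
\end{equation}
Here $\Ai$ stands for the function $(s,y)\mapsto\Ai(s)$, and $\int$ without a differential means integration over $\C$ against $dy\,dp$.

For $b\in C_b^\infty$ let $[b]=U\tilde bU^{-1}$. Then $[b][c]=[bc]$, and the Leibniz rule gives, on $\mathcal S'$,
\begin{align}
\kappa[b]&=[b]\kappa+[b_x],\label{c1}\\
P[b]&=[b]P+[b_y-b_{xx}]-2[b_x]\kappa,\label{c2}\\
\partial_y[b]&=[b]\partial_y+[b_y]-2[b_x]y.\label{c3}
\end{align}
We use the spaces
\[
H_m=\{f;\ \|f\|_m:=\|\jb\kappa^mf\|_{L^2(\C)}<\infty\},\qquad H=H_{1/4}.
\]
For $m>1$ we have $H_m\subset L^1$ and $1\in H_{-m}$.

\begin{lemma}\label{mult}
Let $|m|\le2$. The norm of $[b]$ on $H_m$ is at most $C\|b\|_{C^2}$. If $b_n\to b$ locally, then $[b_n]\to[b]$ strongly on $H_m$.
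\end{lemma}
\begin{proof}
For $m=0$ both statements are clear. For $m=2$ they follow from $\kappa^2[b]=[b]\kappa^2+2[b_x]\kappa+[b_{xx}]$. Duality and interpolation give the bound for the other values of $m$. Strong convergence follows since $H_2$ is dense in $H_m$.
\end{proof}

The inverse of $P$ is the Cauchy operator
\[
(\cC g)(\kappa)=\frac1{2\pi}\int\frac{g(\kappa')}{\kappa-\kappa'} ,
\]
where the integration is in $\kappa'$. For $V\in C_b^\infty$ we give the space
\[
\cD_V=\{f\in H_{-3/4};\ (P-[V])f\in H\}
\]
its graph norm, and we write $\cD=\cD_0$.

\begin{lemma}\label{cauchy}
The operator $\cC$ is bounded from $H$ to $H_{-3/4}$ and compact from $H$ to $H_{-7/4}$. It maps $H$ onto $\cD$, with inverse $P$.
\end{lemma}
\begin{proof}
The kernel $|\kappa|^{-3/4}|\kappa-\kappa'|^{-1}|\kappa'|^{-1/4}$ is bounded on $L^2(\C)$, by Schur's test with the function $|\kappa|^{-1}$. This proves boundedness. Since $P\cC g=g$, the first derivatives of $\cC g$ are locally bounded in $L^2$. Compactness follows from Rellich's theorem and the gain in the weight. Finally, if $f\in\cD$, then $f-\cC Pf$ is an entire function in $H_{-3/4}$. It tends to zero at infinity by the mean value property, so it vanishes.
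\end{proof}

\begin{lemma}\label{reg}
Let $V\in C_b^\infty$ and $b\in C_c^\infty(\R^2)$. Then $[b]$ is bounded from $\cD_V$ to $H_2$ and Hilbert--Schmidt from $\cD_V$ to $H$. Both norms are bounded in terms of $b$ and $\|V\|_{C^2}$. In particular, $\cD_V=\cD$ if $V$ has compact support.
\end{lemma}
\begin{proof}
Let $f\in\cD_V$ and $F=U^{-1}f$. Locally in $y$ we have $F\in L^2_yW^{-1,2}_s$ and $(\partial_y-\partial_s^2+s-\tilde V)F\in L^2$. Multiplying by a cutoff and applying the Fourier transform gains one $s$-derivative. After three such steps with nested cutoffs, $\tilde bF$, $\partial_s^2(\tilde bF)$ and $\partial_y(\tilde bF)$ are bounded in $L^2$ by the graph norm of $f$. This gives the bound in $H_2$.

The functions $\tilde bF$ are supported in a fixed square. Expanding in Fourier series on a larger square, we see that the embedding of such functions into $L^2_yW^{1/4,2}_s$ is Hilbert--Schmidt, because
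\[
\sum_{j,k\in\mathbb Z}\frac{\jb j^{1/2}}{1+j^4+k^2}<\infty .
\]
For the last assertion take $b=V$.
\end{proof}

\section{Tau-functions}

In this section $V\in C_c^\infty(\R^2)$ is real. We recall the $\tau$-function of \cite{QRo} and express it through $\cC$.

Let $\mathcal A_1>\mathcal A_2>\cdots$ be the stationary Airy line ensemble \cite{PS,CH}. It is a family of random continuous curves $\mathcal A_i(y)$. For distinct $y_1,\dots,y_n$ and $f_j\in C_c(\R)$,
\begin{equation}\label{corr}
\E\prod_{j=1}^n\sum_{i}f_j(\mathcal A_i(y_j))=\int_{\R^n}\det\big[-G(s_j,y_j;s_k,y_k)\big]_{j,k=1}^n\prod_{j=1}^nf_j(s_j)\,ds ,
\end{equation}
where $-G$ is the transposed extended Airy kernel:
\begin{equation}\label{G}
G(s,y;s',y')=\int_\R e^{-\lambda(y-y')}\big(\mathbf 1_{y>y'}-\mathbf 1_{\lambda<0}\big)\Ai(s-\lambda)\Ai(s'-\lambda)\,d\lambda .
\end{equation}
Set
\[
I(V)=\sum_i\int_\R\tilde V(\mathcal A_i(y),y)\,dy,\qquad Z(V)=\E\,e^{I(V)} .
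\]
For $t>0$, $z=(x,y)$ and a function $b$ we write
\[
\varepsilon=t^{1/3},\qquad b_{t,z}(x',y')=b(x+\varepsilon x',\,y+\varepsilon^2y').
\]

\begin{proposition}[Quastel--Rodriguez {\cite[Section 1.1]{QRo}}]\label{QR}
The function $\tau(t,z)=Z(\varepsilon^2V_{t,z})$ is finite, positive and smooth for $t>0$. The pair
\[
u=2\partial_x^2\log\tau,\qquad v=2\partial_x\partial_y\log\tau
\]
satisfies the two differential equations in \eqref{KP} for $t>0$.
\end{proposition}

In \cite{QRo} the longitudinal variable is $r=-x$ and the unknown is $-u$. The result is derived there from a Fredholm determinant for $\tau$ and \cite[Theorem 1.3]{QRe}, which gives the equation with this choice of $v$.

For Hilbert--Schmidt operators we use the determinant $\det_2(1-M)=\det((1-M)e^{M})$ and the following standard facts \cite{GGK}:
\begin{gather}
{\det}_2\big((1-M)(1-M')\big)={\det}_2(1-M)\,{\det}_2(1-M')\,e^{-\operatorname{tr}MM'},\label{cocycle}\\
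|{\det}_2(1-M)|\,\|(1-M)^{-1}\|\le\exp\big(C(1+\|M\|_{HS}^2)\big).\label{carleman}
\end{gather}
By Lemma \ref{reg} the operator $[V]\cC$ is Hilbert--Schmidt on $H$, so we may define
\[
d(V)={\det}_2(1-[V]\cC).
\]
Determinantal formulas of the next kind appear in \cite{BCR,QRo}. We give a proof in the form that we need.

\begin{lemma}\label{pos}
We have $d(V)=\E\exp(I(V)-\E I(V))$. Consequently $1-[V]\cC$ is invertible on $H$, and $\log d(V)$ is a convex function of $V$.
\end{lemma}
\begin{proof}
The Airy transform $f\mapsto\int\Ai(s-\lambda)f(s,y)\,ds$ is $U$ followed by the inverse Fourier transform in $p$. Let $\eta$ be dual to $y$. In the variables $(\lambda,\eta)$, the operator with kernel $G$ and the operator $U^{-1}\cC U$ are both multiplication by $(\lambda+i\eta)^{-1}$. Hence they agree on test functions.

The term of \eqref{G} containing $\mathbf 1_{\lambda<0}$ is continuous. The other term is the kernel of $e^{(y-y')(\partial_s^2-s)}$ for $y>y'$, which is the heat kernel times a locally bounded factor. Thus $G$ is locally square integrable, and $\tilde VG$ is Hilbert--Schmidt on $L^2(Q)$ for a compact set $Q\supset\operatorname{supp}\tilde V$. By the interior regularity used in Lemma \ref{reg}, both $\tilde VG$ and $U^{-1}[V]\cC U$ take their values in $L^2(Q)\cap U^{-1}H$, and they agree on this space. So they have the same nonzero eigenvalues with the same multiplicities, and $d(V)=\det_2(1-\tilde VG)$.

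Integrating \eqref{corr} over $y_1,\dots,y_n$ gives
\[
\E I(V)^n=\int_{Q^n}\det[-G(z_j;z_k)]_{j,k=1}^n\prod_j\tilde V(z_j)\,dz .
\]
Each cycle of a permutation contributes an absolutely convergent integral. We separate the fixed points, each of which contributes $\E I(V)$. The Hilbert--Carleman series for $\det_2$ \cite{GGK} then gives
\[
\sum_{n\ge0}\frac{\theta^n}{n!}\E I(V)^n=e^{\theta\,\E I(V)}\,{\det}_2(1-\theta\tilde VG),
\]
and this series is entire in $\theta$. The same computation for $|V|$ shows that $\E e^{\theta|I(V)|}<\infty$, so the sum and the expectation may be exchanged. This proves the formula. In particular $d(V)>0$, which gives the invertibility. Convexity follows from H\"older's inequality, because $I$ is linear.
\end{proof}

\begin{lemma}\label{ell}
Put $\ell(V)=\partial_a\log Z(V(\cdot+a,\cdot))|_{a=0}$. Then
\[
\ell(V)=\frac1{2\pi}\int h,\qquad h=(1-[V]\cC)^{-1}[V]1 .
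\]
\end{lemma}
\begin{proof}
Let $G_a$ be given by \eqref{G} with $\mathbf 1_{\lambda<a}$ in place of $\mathbf 1_{\lambda<0}$. Then $G(s-a,y;s'-a,y')=e^{a(y-y')}G_a(s,y;s',y')$, and the exponential factor does not affect the determinant. By Lemma \ref{pos},
\[
\log Z(V(\cdot+a,\cdot))=\iint\tilde V(s,y)\int_{-\infty}^a\Ai(s-\lambda)^2\,d\lambda\,ds\,dy+\log{\det}_2(1-\tilde VG_a).
\]
At $a=0$ the derivative of $G_a$ is the rank one kernel $-\Ai(s)\Ai(s')$. The two terms therefore have derivatives $\iint\Ai\,\tilde V\Ai$ and $\iint\Ai\,((1-\tilde VG)^{-1}-1)\tilde V\Ai$. We add them and use \eqref{UAi}.
\end{proof}

\section{Dressing operators and uniform invertibility}

We now allow an arbitrary $\Phi\in\cL$ and put $V=\Phi_{xx}$. The operator $[V]$ does not decay in $\kappa$, and we remove it by a dressing. Define
\begin{equation}\label{w}
w_1=-\tfrac12\Phi_x,\qquad w_2=\tfrac14\big(\Phi_{xx}-\Phi_y+\tfrac12\Phi_x^2\big),\qquad r=\partial_yw_2-\partial_x^2w_2-Vw_2 .
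\end{equation}
These functions belong to $C_b^\infty$ and satisfy
\begin{equation}\label{weq}
2\partial_xw_1=-V,\qquad2\partial_xw_2=\partial_yw_1-\partial_x^2w_1-Vw_1 .
\end{equation}
For $K\ge1$ put $\chi_K=\chi(|\kappa|/K)$ and $\sigma=(1-\chi_K)/\kappa$. Then $|\sigma|\le1/K$, and the functions $P\sigma^j$ have compact support. Set
\[
D=1+[w_1]\sigma+[w_2]\sigma^2 .
\]
From \eqref{c2}, \eqref{weq} and $\kappa\sigma=1-\chi_K$ we obtain
\begin{equation}\label{dress}
(P-[V])D=DP+\cE,\qquad\cE=\cE_0+[r]\sigma^2,
\end{equation}
where
\[
\cE_0=-[V]\chi_K+2[\partial_xw_2]\chi_K\sigma+[w_1](P\sigma)+[w_2](P\sigma^2).
\]
Each term of $\cE_0$ contains a compactly supported function of $\kappa$. By Lemma \ref{mult}, the operators
\begin{equation}\label{maps}
\cE:H_{-7/4}\to H,\qquad\cE:H_{-3/4}\to H_{5/4},\qquad D-1:H\to H_{5/4}
\end{equation}
are bounded. They are polynomials in $\Phi$ without constant term, continuous for the norm $\|\nabla\Phi\|_{C^5}$. They also converge strongly when $\Phi$ converges locally. On $H$ we define
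\begin{equation}\label{A}
A=A(\Phi)=D+\cE\cC,\qquad\text{so that}\qquad(P-[V])D\cC=A .
\end{equation}
The operator $\cE\cC$ is compact on $H$ by Lemma \ref{cauchy}.

Let $\cL_c$ be the set of $\Phi\in\cL$ such that $\nabla\Phi$ has compact support. For $R\ge1$ define the truncation
\[
(T_R\Phi)(z)=\chi(|z|/R)\,(\Phi(z)-\Phi(0)).
\]
Since $|\Phi(z)-\Phi(0)|\le C|z|$, the operators $T_R$, $R\ge1$, map any box into one larger box. Moreover $T_R\Phi\in\cL_c$, and $T_R\Phi\to\Phi$ locally as $R\to\infty$.

\begin{proposition}\label{inv}
For every box $\fB$ there are $K$ and $C$ such that $A(\Phi)$ is invertible on $H$ and $\|A(\Phi)^{-1}\|\le C$ for all $\Phi\in\fB$.
\end{proposition}
\begin{proof}
Choose a box $\fB_1$ containing $\fB$ and all $T_R\fB$. Choose a box $\fB_2$ containing $\fB_1$ and all $(1-T_R)\fB_1$. Fix $K$ so large that $\|D-1\|\le1/4$ on both $H$ and $H_{-3/4}$ for all $\Phi\in\fB_2$.

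In the first three steps $\Phi\in\fB_1\cap\cL_c$, and all constants are independent of $\Phi$. Write
\[
\Phi^\inn=T_R\Phi,\qquad\Phi^\out=\Phi-\Phi^\inn,
\]
and use the same superscripts for the associated functions and operators.

\emph{Step 1. The outer part.} There is an $R$ such that $\|\cE^\out\cC\|\le1/4$ on $H$ for all such $\Phi$. Indeed, if $R_n\to\infty$ and $\Phi_n\in\fB_1$, then $(1-T_{R_n})\Phi_n\to0$ locally. The corresponding operators $\cE:H_{-7/4}\to H$ tend to zero strongly. Since $\cC:H\to H_{-7/4}$ is compact, the products $\cE\cC$ tend to zero in norm.

Fix such an $R$. Then $\|A^\out-1\|\le1/2$. By \eqref{A}, the operator
\[
\Gamma=D^\out\cC(A^\out)^{-1}
\]
is a right inverse of $P-[V^\out]$, and it is uniformly bounded from $H$ to $\cD_{V^\out}$. As $V^\out$ has compact support, $\cD_{V^\out}=\cD$. By Lemmas \ref{cauchy} and \ref{pos} the map $P-[V^\out]:\cD\to H$ is bijective. Hence $\Gamma$ is its inverse:
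\[
\Gamma=\cC(1-[V^\out]\cC)^{-1}.
\]

\emph{Step 2. The inner part.} Put $M=[V^\inn]\Gamma$. Fix $b\in C_c^\infty$ equal to $1$ on $|z|\le2R$. Then $M=[V^\inn][b]\Gamma$, and Lemmas \ref{mult} and \ref{reg} give $\|M\|_{HS}\le C$. For real $\theta$,
\[
1-[V^\out+\theta V^\inn]\cC=(1-\theta M)(1-[V^\out]\cC).
\]
By \eqref{cocycle} there is a constant $c$ such that
\[
{\det}_2(1-\theta M)=e^{F(\theta)+c\theta},\qquad F(\theta)=\log d(V^\out+\theta V^\inn)-\log d(V^\out).
\]
The left side is $1+O(\theta^2)$, so $c=-F'(0)$. By Lemma \ref{pos} the function $F$ is convex, and $F(0)=0$. Therefore
\[
{\det}_2(1-M)=e^{F(1)-F'(0)}\ge1 ,
\]
and \eqref{carleman} gives $\|(1-M)^{-1}\|\le C$.

\emph{Step 3. A lower bound for $A$.} Let $g\in H$ and $f=D\cC g$. By \eqref{A} we have $f\in\cD_V=\cD$ and
\[
Ag=(P-[V])f=(1-M)(P-[V^\out])f .
\]
Thus $f=\Gamma(1-M)^{-1}Ag$, and
\[
\|\cC g\|_{-3/4}\le2\|f\|_{-3/4}\le C\|Ag\|_{1/4}.
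\]
Since $Dg=Ag-\cE\cC g$, it follows from \eqref{maps} that
\begin{equation}\label{lower}
\|g\|_{1/4}\le C\|Ag\|_{1/4}.
\end{equation}

\emph{Step 4. General data.} For $\Phi\in\fB$ the operators $A(T_n\Phi)$ converge strongly to $A(\Phi)$. So \eqref{lower} holds for $A(\Phi)$ as well. This operator is a compact perturbation of the invertible operator $D$, hence it has index zero. The proposition follows.
\end{proof}

\section{Renormalization of the tau-function}

We split $\ell(V)$ into a functional that is bounded on boxes and one explicit term. The latter may diverge, but its derivatives under translation do not.

Fix a box $\fB$ and the number $K$ of Proposition \ref{inv}. For $\Phi\in\fB$ set
\begin{equation}\label{N}
\cN(\Phi)=-\int\cE_01+\int(\cE\cC+D-1)A^{-1}\cE1 .
\end{equation}
The first integrand lies in $H_2$. By \eqref{maps} we have $\cE1\in H$, and the second integrand lies in $H_{5/4}$. So both integrals converge. We also write
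\[
B(b,g)=\int[b]g .
\]
This is defined in two cases.
\begin{itemize}
\item If $b\in C_b^\infty$ and $g\in H_{9/8}$, Lemma \ref{mult} shows that $|B(b,g)|\le C\|b\|_{C^2}\|g\|_{9/8}$, and that $B(\cdot,g)$ is continuous for local convergence.
\item Suppose that $b\in C_c^\infty$, and that $g$ is smooth with all derivatives $O(\jb\kappa^n)$ for one $n$. Integration by parts in $p$ shows that $U^{-1}g$ is smooth. Hence $[b]g\in\mathcal S$.
\end{itemize}

\begin{lemma}\label{ren}
For $\Phi\in\fB\cap\cL_c$ we have $2\pi\,\ell(\Phi_{xx})=\cN(\Phi)-B(r,\sigma^2)$.
\end{lemma}
\begin{proof}
Put $g=-A^{-1}\cE1\in H$ and $\psi=D(1+\cC g)$. By \eqref{dress},
\[
(P-[V])\psi=Dg+\cE1+\cE\cC g=0 .
\]
We have $\psi-1\in H_{-3/4}$ and $(P-[V])(\psi-1)=[V]1\in\mathcal S$, so $\psi-1\in\cD$. Therefore $h=P\psi=[V]\psi$ belongs to $H_2$, and $\psi=1+\cC h$. This shows that $h$ is the function of Lemma \ref{ell}.

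The equation for $g$ reads
\begin{equation}\label{geq}
g=-\cE1-(\cE\cC+D-1)g .
\end{equation}
Since $r$ has compact support, $\cE1\in\mathcal S$. Thus $g\in L^1$.

For $j=1,2$ the function $\sigma^j(1+\cC g)$ lies in $\cD$, and $w_j$ has compact support. By Lemma \ref{reg}, $F=(D-1)(1+\cC g)$ belongs to $H_2\subset L^1$. Also $PF=h-g\in L^1$, and hence $\int PF=0$. We conclude that $2\pi\ell=\int h=\int g$. Integrating \eqref{geq} gives the result.
\end{proof}

The function $\sigma^2$ just fails to be integrable, so $B(r,\sigma^2)$ need not be defined for $r\in C_b^\infty$.

\begin{lemma}\label{Lam}
There are linear functionals $\Lambda_1,\Lambda_2$ on $C_b^\infty$, continuous for local convergence and bounded by $C\|\cdot\|_{C^5}$, such that
\[
B(b_x,\sigma^2)=\Lambda_1(b),\qquad B(b_y,\sigma^2)=\Lambda_2(b)\qquad\text{for }b\in C_c^\infty .
\]
\end{lemma}
\begin{proof}
It suffices to write each left side as a finite sum of terms $B(\partial^\alpha b,g)$ with $|\alpha|\le3$ and $g\in H_{9/8}$. For $b\in C_c^\infty$, the integrals of $P[b]g$ and $\partial_y[b]g$ vanish. So \eqref{c2} and \eqref{c3} give
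\begin{align}
2B(b_x,\kappa g)&=B(b_y-b_{xx},g)+B(b,Pg),\label{i1}\\
B(b_y,g)&=2B(b_x,yg)-B(b,\partial_yg).\label{i2}
\end{align}
Substituting \eqref{i2} into \eqref{i1}, we get
\begin{equation}\label{i3}
2B(b_x,pg)=B(b,\partial_pg)+iB(b_{xx},g).
\end{equation}

For $B(b_x,\sigma^2)$ we write $\sigma^2=\chi_K\sigma^2+\kappa\sigma^3$ and apply \eqref{i1} with $g=\sigma^3\in H_{9/8}$.

For $B(b_y,\sigma^2)$ we write $\sigma^2=g_0+g_1$ with $g_0=\chi(p/\jb y^{1/2})\sigma^2$. On the support of $g_0$ we have $\jb\kappa\le C\jb y$, and so
\[
\|g_0\|_{9/8}^2\le C\int_\R\jb y^{9/4-4+1/2}\,dy<\infty .
\]
Put $h=2yg_1$. By \eqref{i2},
\[
B(b_y,g_1)=B(b_x,h)-B(b,\partial_yg_1),
\]
and $\partial_yg_1=O(\jb\kappa^{-3})$ belongs to $H_{9/8}$. The function $h$ is supported in $|p|\ge\jb y^{1/2}$, and $|\partial_p^jh|\le C_j\jb\kappa^{-1}|p|^{-j}$. Two applications of \eqref{i3} yield
\[
B(b_x,h)=B\Big(b,\partial_p\frac h{2p}\Big)+iB\Big(b_x,\partial_p\frac h{4p^2}\Big)-B\Big(b_{xxx},\frac h{4p^2}\Big).
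\]
The three functions of $\kappa$ on the right are $O(\jb\kappa^{-1}p^{-2})$. They belong to $H_{9/8}$, because
\[
\int_{|p|\ge\jb y^{1/2}}\jb\kappa^{1/4}p^{-4}\,dp\le C\jb y^{-5/4}. \qedhere
\]
\end{proof}

\section{Proofs of the main results on existence}

We obtain a formula for $(u,v)$ that makes sense on all of $\cL$, and then pass to the limit from truncated data.

\begin{proof}[Proof of Theorem \ref{T1}]
The system \eqref{KP} is invariant under $(u,v)(t,x,y)\mapsto(u,-v)(-t,-x,y)$, which corresponds to replacing $\Phi$ by $\Phi(-x,y)$. So it suffices to consider $0\le t\le T$. Let $\fB_1$ be a box containing $\fB$ and all $T_R\fB$. The functions $\Phi_{t,z}$ with $\Phi\in\fB_1$, $0<t\le T$ and $z\in\R^2$ lie in one box. We apply Sections 4 and 5 to this box. The constants below are uniform in $\Phi\in\fB_1$, $t$ and $z$.

\emph{Step 1. The formula.} By \eqref{w}, the functions $V,w_1,w_2,r$ associated with $\Phi_{t,z}$ are
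\begin{equation}\label{hom}
\varepsilon^2V_{t,z},\qquad\varepsilon(w_1)_{t,z},\qquad\varepsilon^2(w_2)_{t,z},\qquad\varepsilon^4r_{t,z}.
\end{equation}
Let $\Phi\in\fB_1\cap\cL_c$, and let $\tau$ be as in Proposition \ref{QR}. Lemma \ref{ren} gives
\[
2\partial_x\log\tau(t,z)=\frac2\varepsilon\,\ell(\varepsilon^2V_{t,z})=\frac1{\pi\varepsilon}\Big(\cN(\Phi_{t,z})-\varepsilon^4B(r_{t,z},\sigma^2)\Big).
\]
We have $\partial_xr_{t,z}=\varepsilon^{-1}\partial_{x'}r_{t,z}$ and $\partial_yr_{t,z}=\varepsilon^{-2}\partial_{y'}r_{t,z}$. By Lemma \ref{Lam}, the solution of Proposition \ref{QR} is therefore
\begin{equation}\label{sol}
\begin{aligned}
u(t,z)&=\frac1{\pi\varepsilon}\,\partial_x\cN(\Phi_{t,z})-\frac{\varepsilon^2}\pi\,\Lambda_1(r_{t,z}),\\
v(t,z)&=\frac1{\pi\varepsilon}\,\partial_y\cN(\Phi_{t,z})-\frac{\varepsilon}\pi\,\Lambda_2(r_{t,z}).
\end{aligned}
\end{equation}
The map $z\mapsto\Phi_{t,z}$ is smooth for the norm $\|\nabla\cdot\|_{C^5}$, so $\cN(\Phi_{t,z})$ is a smooth function of $z$. We take \eqref{sol} as the definition of $u$ and $v$ for every $\Phi\in\fB_1$.

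\emph{Step 2. The estimate.} In this step, $O(\varepsilon^j)$ denotes a bound that also holds for each derivative in $z$. By \eqref{hom}, the operators \eqref{maps} associated with $\Phi_{t,z}$ are $O(\varepsilon)$. By Proposition \ref{inv} and the identity $\partial A^{-1}=-A^{-1}(\partial A)A^{-1}$, we have $A^{-1}=O(1)$. Hence the second integral in \eqref{N} is $O(\varepsilon^2)$. The terms of the first integral that contain $V$ or $w_2$ are also $O(\varepsilon^2)$. This leaves
\[
\cN(\Phi_{t,z})=\tfrac\varepsilon2\,B\big((\Phi_x)_{t,z},P\sigma\big)+O(\varepsilon^2).
\]
By \eqref{UAi}, $B(b,P\sigma)$ is the integral of $b$ against a fixed rapidly decreasing function. The total integral of this function is $\int P\sigma=2\pi$. Thus
\[
|B(b,P\sigma)-2\pi b(0)|\le C\|\nabla b\|_{C^0},
\]
and we obtain
\[
\cN(\Phi_{t,z})=\pi\varepsilon\,\Phi_x(z)+O(\varepsilon^2).
\]
Since $\Lambda_j(r_{t,z})=O(1)$, the estimate \eqref{main} follows from \eqref{sol}, for all $\Phi\in\fB_1$. We set $u(0)=\Phi_{xx}$ and $v(0)=\Phi_{xy}$.

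\emph{Step 3. Continuity.} Let $t_n\to t>0$, and let $\Phi_n\to\Phi$ locally in $\fB_1$. For fixed $z$ we have $(\Phi_n)_{t_n,z}\to\Phi_{t,z}$ locally. So the operators $D$, $\cE_0$, $\cE$ and $A$ converge strongly. The inverses $A^{-1}$ are uniformly bounded, hence they also converge strongly. Therefore the values of $\cN$, $\Lambda_1$ and $\Lambda_2$ in \eqref{sol} converge for each $z$. By the bounds of Step 2, their $z$-derivatives converge as well.

Together with \eqref{main}, this shows that for every multi-index $\alpha$ the map
\begin{equation}\label{cont}
[0,T]\times\fB_1\ni(t,\Phi)\longmapsto(\partial^\alpha u,\partial^\alpha v)(t,0)
\end{equation}
is continuous. It is uniformly continuous, since its domain is compact. The formula \eqref{sol} commutes with translations, and $\fB_1$ is invariant under them. It follows that $u,v\in C([0,T];C_b^\infty)$.

\emph{Step 4. The equation.} For $\Phi\in\fB$, let $(u_n,v_n)$ correspond to $T_n\Phi\in\fB_1\cap\cL_c$. By Proposition \ref{QR} and \eqref{main}, these real functions satisfy $\partial_xv_n=\partial_yu_n$ and
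\[
12\big(u_n(t)-u_n(0)\big)=\int_0^t\big(\partial_x^3u_n+6u_n\partial_xu_n+3\partial_yv_n\big)\,dt' .
\]
By Steps 2 and 3 we may let $n\to\infty$. Thus $(u,v)$ is real and satisfies the same relations. In particular $u\in C^1([0,T];C_b^\infty)$. The functions $u_n,v_n$ are those of Proposition \ref{QR}, so their limit does not depend on $T$, $K$ or the boxes. We have obtained a global solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Part (ii) follows from the uniform continuity of \eqref{cont} and translation invariance.

For (i), insert $\Phi^\theta=(1-\theta)\Phi+\theta\Phi'\in\fB$ in \eqref{sol} and differentiate in $\theta\in[0,1]$. By Proposition \ref{inv}, each derivative of $\cN$ for the norm $\|\nabla\cdot\|_{C^5}$ is bounded on the box. Hence, for $|\alpha|\le k+1$,
\[
|\partial_\theta\partial_z^\alpha\cN(\Phi^\theta_{t,z})|\le C\varepsilon\,\|\nabla\Phi-\nabla\Phi'\|_{C^{k+6}} .
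\]
The function $r$ contains at most three derivatives of $\nabla\Phi$. So, for $|\alpha|\le k$, Lemma \ref{Lam} bounds $\partial_\theta\partial_z^\alpha\Lambda_j(r_{t,z})$ by $C\|\nabla\Phi-\nabla\Phi'\|_{C^{k+8}}$. Integration in $\theta$ completes the proof.
\end{proof}

\section{Uniqueness of bounded solutions}

We prove Theorem \ref{T2} by a weighted energy estimate. The difficulty is the flux carried by waves with large slope $\eta/\xi$, which travel arbitrarily fast. Here $(\xi,\eta)$ is dual to $(x,y)$.

By the reflection used in Section 6 we may assume $J=[0,T]$. Rescale time to remove the factor $12$, and put
\[
q=u-u',\qquad\zeta=v-v',\qquad f=3(u+u')q .
\]
Then
\begin{equation}\label{diff}
q_t=q_{xxx}+f_x+3\zeta_y,\qquad\zeta_x=q_y,\qquad q(0)=f(0)=0 .
\end{equation}
All spatial derivatives of $q$, $\zeta$, $f$ and $f_t$ are bounded. The constants below may depend on these bounds and on $T$. For a symbol $m(\xi,\eta)$ we denote by $m(\partial)$ the corresponding Fourier multiplier.

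\subsection{Estimates for fast waves}

Let $\beta(a)=\chi(a)-\chi(2a)$. For $\mu\in2^{\mathbb Z}$ and $\nu\in\{1,2,4,\dots\}$ set
\[
m_{\mu,\nu}=\beta(\xi/\mu)\,\beta_\nu(\eta/\xi),\qquad\zeta_{\mu,\nu}=m_{\mu,\nu}(\partial)\zeta ,
\]
where $\beta_1=\chi$ and $\beta_\nu=\beta(\cdot/\nu)$ for $\nu\ge2$. With $\omega=-\xi^3+3\eta^2/\xi$, the system \eqref{diff} gives
\begin{equation}\label{duh}
\zeta_{\mu,\nu}(t)=\int_0^t\big(i\eta\,m_{\mu,\nu}\,e^{i(t-t')\omega}\big)(\partial)f(t')\,dt' .
\end{equation}
Let $R\in\{1,4,16,\dots\}$. We call $(\mu,\nu)$ \emph{fast} if $\mu\le1/R$ or $\nu>\sqrt R$. The sum of the remaining symbols is
\[
m_R=(1-\chi(R\xi))\,\chi\big(\eta/(\sqrt R\,\xi)\big).
\]

\begin{lemma}\label{fast}
For every translate $Q$ of $[0,R]\times[0,\sqrt R]$,
\[
\sum_{\mathrm{fast}}\|\zeta_{\mu,\nu}\|_{L^2([0,T]\times Q)}\le CR^{3/8}.
\]
\end{lemma}
\begin{proof}
Note that $|Q|^{1/2}=R^{3/4}$. We distinguish three cases.

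\emph{Case 1: $\mu\nu^2\le1$.} A fast pair then has $\mu\le1/R$. In the variables $(\xi/\mu,\eta/(\mu\nu))$, the function $\omega$ is bounded with all its derivatives on the support of $m_{\mu,\nu}$. So the kernel in \eqref{duh} has $L^1$ norm $O(\mu\nu)$, and $|\zeta_{\mu,\nu}|\le C\mu\nu$. The sum of these bounds is $O(R^{-1/2})$, so this case contributes $O(R^{1/4})$.

In the other two cases $\mu\nu^2>1$, and a fast pair has $\nu>\sqrt R$. In particular $\nu\ge2$, and on the support of $m_{\mu,\nu}$ the size of $\eta$ is comparable to $\mu\nu$.

\emph{Case 2: $\mu\ge\nu^{-1/2}$.} Since $\partial_y^4\zeta$ is bounded, $|\zeta_{\mu,\nu}|\le C(\mu\nu)^{-4}$. The sum of these bounds is $O(R^{-1})$.

\emph{Case 3: $\nu^{-2}<\mu<\nu^{-1/2}$.} Now $|\omega|$ is comparable to $\mu\nu^2$ on the support. Put $n=\eta\,m_{\mu,\nu}/\omega$. Integrating \eqref{duh} by parts and using $f(0)=0$, we get
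\begin{equation}\label{parts}
\zeta_{\mu,\nu}(t)=\int_0^t\big((e^{i(t-t')\omega}-1)\,n\big)(\partial)f_t(t')\,dt' .
\end{equation}
The kernel of $n$ has $L^1$ norm $O(1/\nu)$. So the term with $-1$ contributes at most
\[
CR^{3/4}\nu^{-1}\le CR^{1/2}\nu^{-1/2}.
\]

We turn to the term with the exponential. Since $1/\mu<\nu^2$ and $1/(\mu\nu)<\nu$, we have
\[
|\partial_\xi^i\partial_\eta^j(e^{it\omega}n)|\le C_{ij}\,\nu^{2i+j-1}\qquad(|t|\le T),
\]
and the support has area $O(1)$. Hence the kernel of $e^{it\omega}n$ has $L^1$ norm $O(\nu^{-10})$ outside the rectangle
\[
Q'=\{|x|\le\nu^{2+1/8},\ |y|\le\nu^{1+1/8}\}.
\]
Up to an error $O(\nu^{-10})$ on $Q$, we may thus replace $f_t(t')$ by its restriction to $Q+Q'$. Because $R<\nu^2$, this restriction has $L^2$ norm $O(\nu^{3/2+1/8})$.

We apply the usual local smoothing argument \cite{KPV}. On each half-line $\pm\xi>0$ the function $\omega$ is monotone in $\xi$, and on the support of $n$ we have $|\partial_\xi\omega|\ge c\nu^2$ and $|n|\le C/\nu$. The change of variable $\xi\mapsto\omega$ and Plancherel's theorem in $(t,y)$ give
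\[
\sup_x\big\|(e^{it\omega}n)(\partial)g\,(x,\cdot)\big\|_{L^2_{t,y}}\le C\nu^{-2}\|g\|_{L^2}.
\]
Integrate the square over the $x$-side of $Q$, and use Minkowski's inequality in $t'$. Altogether,
\[
\|\zeta_{\mu,\nu}\|_{L^2([0,T]\times Q)}\le CR^{1/2}\nu^{-3/8}.
\]
For each $\nu$ there are $O(\log\nu)$ values of $\mu$. Summing over $\nu>\sqrt R$ gives $O(R^{5/16}\log2R)$.
\end{proof}

\subsection{The weighted energy estimate}

\begin{proof}[Proof of Theorem \ref{T2}]
We first identify the part of $\zeta$ at $\xi=0$. Let $\Pi_\mu$ be the multiplier with symbol $\chi(\xi/\mu)$. By Lemma \ref{fast}, as $\mu\to0$ the functions $\Pi_\mu\zeta$ converge in the sense of distributions to
\[
e=\zeta-m_R(\partial)\zeta-\sum_{\mathrm{fast}}\zeta_{\mu,\nu}.
\]
Being this limit, $e$ is bounded, is independent of $R$, and satisfies $e_x=0$.

Let $q_\infty$ be a weak-$*$ limit point of $\Pi_\mu q$. Apply $\Pi_\mu$ to \eqref{diff}, and note that $\Pi_\mu\partial_x$ has norm $O(\mu)$ on $L^\infty$. We obtain
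\[
\partial_yq_\infty=0,\qquad\partial_tq_\infty=3e_y .
\]
Hence $e_{yy}=0$. As $e$ is bounded, it depends only on $t$. So \eqref{diff} remains true with $\zeta'=\zeta-e$ in place of $\zeta$.

Put
\[
\phi=(1+x^2/R^2+y^2/R)^{-2},\qquad E(t)=\iint\phi\,q^2\,dx\,dy .
\]
Since $\zeta_x=q_y$, we have $m_R(\partial)\zeta=\sqrt R\,n_R(\partial)q$ with $n_R=\eta\,m_R/(\sqrt R\,\xi)$. This symbol satisfies
\[
|\partial_\xi^i\partial_\eta^jn_R|\le C_{ij}R^{i+j/2}.
\]
Rescaling to $R=1$ shows that $n_R(\partial)$ is bounded on $L^2(\phi\,dx\,dy)$ uniformly in $R$. Tile the plane by the rectangles of Lemma \ref{fast}. The sum of $\sup_Q\phi$ over the tiles is bounded uniformly in $R$. Therefore
\begin{equation}\label{flux}
\frac1R\int_0^t\!\!\iint\phi\,\zeta'^2\le C\int_0^tE+CR^{-1/4}.
\end{equation}

Multiply \eqref{diff} by $2\phi q$ and integrate by parts. With $b=3(u+u')$,
\[
E'=\iint\Big(3\phi_x(q_x^2+\zeta'^2)-6\phi_yq\zeta'+(\phi b_x-\phi_xb-\phi_{xxx})q^2\Big).
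\]
We have $|\partial_x^j\phi|\le CR^{-j}\phi$ and $|\phi_y|\le CR^{-1/2}\phi$, so that
\[
E'\le CE+\frac CR\iint\phi\,(q_x^2+\zeta'^2).
\]
One more integration by parts and $\iint\phi\le CR^{3/2}$ give
\[
\frac1R\iint\phi\,q_x^2\le CE+\frac C{R^2}\iint\phi\,q_{xx}^2\le CE+CR^{-1/2}.
\]
Combining this with \eqref{flux} and $E(0)=0$, we arrive at
\[
E(t)\le C\int_0^tE+CR^{-1/4}.
\]
By Gr\"onwall's inequality, $E(t)\le CR^{-1/4}$ on $[0,T]$. Since $\phi\to1$ pointwise as $R\to\infty$, it follows that $q=0$. Then \eqref{diff} gives $\zeta_x=\zeta_y=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} J. E. Avron and I. W. Herbst, Spectral and scattering theory of Schr\"odinger operators related to the Stark effect, Comm. Math. Phys. 52 (1977), 239--254.
\bibitem{BPP} M. Boiti, F. Pempinelli and A. K. Pogrebkov, IST of KPII equation for perturbed multisoliton solutions, arXiv:1212.6793.
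\bibitem{BCR} A. Borodin, I. Corwin and D. Remenik, Multiplicative functionals on ensembles of non-intersecting paths, Ann. Inst. H. Poincar\'e Probab. Statist. 51 (2015), 28--58.
\bibitem{Bo} J. Bourgain, On the Cauchy problem for the Kadomtsev--Petviashvili equation, Geom. Funct. Anal. 3 (1993), 315--341.
\bibitem{Ch} X. Chen, Scattering for the KP-II equation, arXiv:2610.13753.
\bibitem{CH} I. Corwin and A. Hammond, Brownian Gibbs property for Airy line ensembles, Invent. Math. 195 (2014), 441--508.
\bibitem{GGK} I. Gohberg, S. Goldberg and N. Krupnik, Traces and Determinants of Linear Operators, Birkh\"auser, 2000.
\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, Oscillatory integrals and regularity of dispersive equations, Indiana Univ. Math. J. 40 (1991), 33--69.
\bibitem{Ko} S. Kotani, Construction of KdV flow: a unified approach, Peking Math. J. 6 (2023), 469--558.
\bibitem{Mi} T. Mizumachi, Stability of line solitons for the KP-II equation in $\R^2$, Mem. Amer. Math. Soc. 238 (2015).
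\bibitem{MST2} L. Molinet, J.-C. Saut and N. Tzvetkov, Remarks on the mass constraint for KP-type equations, SIAM J. Math. Anal. 39 (2007), 627--641.
\bibitem{MST} L. Molinet, J.-C. Saut and N. Tzvetkov, Global well-posedness for the KP-II equation on the background of a non-localized solution, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 28 (2011), 653--676.
\bibitem{PS} M. Pr\"ahofer and H. Spohn, Scale invariance of the PNG droplet and the Airy process, J. Stat. Phys. 108 (2002), 1071--1106.
\bibitem{QRe} J. Quastel and D. Remenik, KP governs random growth off a 1-dimensional substrate, Forum Math. Pi 10 (2022), e10.
\bibitem{QRo} J. Quastel and C. A. Rodriguez, Airy path integral representation for the Kadomtsev--Petviashvili equation, arXiv:2611.31500.
\bibitem{SW} G. Segal and G. Wilson, Loop groups and equations of KdV type, Publ. Math. IH\'ES 61 (1985), 5--65.
\bibitem{Wa} Y. Wang, Global well-posedness of the Korteweg--de Vries equation with smooth non-decaying initial data, arXiv:2612.41665.
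\bibitem{Wi} M. V. Wickerhauser, Inverse scattering for the heat operator and evolutions in $2+1$ variables, Comm. Math. Phys. 108 (1987), 67--89.
\bibitem{Zh} S. Zhang, Asymptotics of Titchmarsh--Weyl functions near the real axis and an application to the KdV hierarchy, arXiv:2608.06034.
\end{thebibliography}

\end{document}
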